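# Chordal Conversion for Nuclear Norm, Entropy and Other Spectral Programs in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semidefinite program over $n\times n$ matrices with $m$ constraints can be solved to high accuracy in time nearly linear in $m+n$ when its extended aggregate sparsity graph has small treewidth. The speedup rests on a completion theorem for the cone $X\succeq0$. It is lost once the problem also contains an upper bound $X\preceq I$, a nuclear norm, or a von Neumann entropy, and no subquadratic high-accuracy algorithm was known for such problems. We prove that treewidth $\tau$ lets all of them be solved to accuracy $\epsilon$ in $(m+n)(\tau\log((m+n)/\epsilon))^{O(1)}$ expected time, for polynomially bounded data. The key is a completion theorem for contractions, in which each elimination front carries a matrix-valued Stieltjes function. Polylogarithmically many unknowns per pair of indices describe this function, so the converted problem again has small treewidth. As a consequence, Hankel nuclear norm denoising of a length-$N$ signal, a problem with no sparsity at all, takes $N\log^{O(1)}(N/\epsilon)$ expected time.

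## 1 Introduction

Consider the following *spectral program*, in which the eigenvalues of a symmetric matrix are confined to an interval and charged a convex cost $f$:

$$\min_{X\in\mathbb S^n}\ \langle C,X\rangle+\operatorname{tr}f(X)\quad\text{s.t.}\quad -I\preceq X\preceq I,\quad \langle A_i,X\rangle\le b_i\ \text{ for }i=1,\dots,m.\tag{SP}$$

With $f=0$, its dual minimizes the nuclear norm $\|C+\sum_iy_iA_i\|_*$ plus a linear term. Other choices of $f$ give quantum entropy maximization and semidefinite least squares. We seek *high-accuracy* algorithms, whose cost is polylogarithmic in $1/\epsilon$ and in the magnitude of the data.

For an ordinary semidefinite program (SDP), with $f=0$ and the one-sided constraint $X\succeq0$, sparsity helps enormously. *Chordal conversion* [9] discards most entries of $X$ and imposes $X\succeq0$ only on small principal submatrices. A completion theorem [10] guarantees that the discarded entries can be restored. When the treewidth is small, this leads to linear time per interior-point iteration [19, 20] and to nearly-linear time overall [11].

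For (SP), the argument fails at its first step.

**Example 1.1 (Star).** Prescribe a zero diagonal and $X[1,j]=a$ for all $j\ge2$. The pattern has treewidth one, and every fully prescribed principal submatrix is a contraction when $|a|\le1$. But the first column of a contraction has norm at most one, so a completion with $-I\preceq X\preceq I$ requires $|a|\le1/\sqrt{n-1}$. ∎

The discarded entries also enter the cost $\operatorname{tr}f(X)$. Rewriting (SP) in standard form does not help, because tying the slack $I-X$ to $X$ takes one equation per entry and destroys all sparsity. This leaves open whether small treewidth can speed up high-accuracy algorithms for (SP). We show that it makes them nearly linear.

### 1.1 Our results: Nearly-linear time for spectral programs

We measure sparsity by the *extended aggregate sparsity graph* of Zhang [19], in which every constraint matrix is made a clique:

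$$\overline G=(\{1,\dots,n\},\overline E),\qquad \overline E=\operatorname{spar}(C)\cup\operatorname{clique}(A_1)\cup\cdots\cup\operatorname{clique}(A_m).$$

A constraint on $\operatorname{tr}X$ is also allowed, and does not count toward $\overline E$.

Our main result, Theorem 3.2, solves (SP) and its dual in $(m+n)(\tau\Lambda)^{O(1)}$ expected time. Here $\tau$ is the width of a tree decomposition of $\overline G$, and $\Lambda$ is the logarithm of the size, the data magnitude and $1/\epsilon$. For polylogarithmic $\tau$, the dependence on $m+n$ is optimal up to logarithmic factors. The theorem covers $f=0$, quadratic $f$, and the entropy.

**Example 1.2 (Nuclear norm and eigenvalue sums).** The dual with $f=0$ minimizes $\|C+\sum_iy_iA_i\|_*$ plus a separable convex quadratic over a box. The sum of the $k$ largest eigenvalues of $S$ equals

$$\min_t\ \Big\{kt+\tfrac12\operatorname{tr}(S-tI)+\tfrac12\|S-tI\|_*\Big\}.$$

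Such sums, as in the Donath–Hoffman partitioning bound [5], can therefore be minimized in a time that does not grow with $k$. ∎

**Example 1.3 (Entropy and least squares).** Substituting $Z=(I+X)/2$ turns (SP) into a problem over $0\preceq Z\preceq I$. Its cost may include $\operatorname{tr}Z\log Z$, the Fermi–Dirac entropy, or $\|Z-Z_0\|_F^2$ for a sparse $Z_0$. After rescaling, the last choice includes the nearest correlation matrix problem [12]. ∎

The result also reaches a problem whose graph is complete.

**Example 1.4 (Hankel denoising).** The standard convex relaxation for fitting a low-order linear system to a signal $b\in\mathbb C^N$ is [8, 15]

$$\min_{x\in\mathbb C^N}\ \tfrac12\|x-b\|^2+\lambda\|\mathcal H(x)\|_*,\qquad \mathcal H(x)=[x_{i+j}]_{0\le i<n_1,\ 0\le j<n_2},\tag{H}$$

where $N=n_1+n_2-1$. Theorem 3.3 solves (H) in time nearly linear in $N$. For $n_1\approx n_2$, this is far less than the time needed to write down $\mathcal H(x)$. ∎

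### 1.2 Prior results: Chordal conversion over the semidefinite cone

Our starting point is Zhang's analysis of chordal conversion [19], from which we take two ideas. First, once each $A_i$ is a clique, each constraint lives in a single bag. Second, the *pairs* of indices within the bags inherit the running intersection property. Unknowns attached to such pairs therefore form a problem of quadratically larger, but still small, width.

Zhang attaches one unknown to each pair, the entry $X[a,b]$. We attach polylogarithmically many. Our main technical contribution, Theorem 3.1, identifies what they should be and proves that they suffice.

The converted problem is an ordinary sparse SDP. By [19], a general-purpose solver handles it in nearly-linear time per iteration. For the overall bound we call the solver of Gu and Song [11], which builds on Dong, Lee and Ye [6].

Those results, and the extension to sparse plus low-rank data in [18], concern the cone $X\succeq0$. They cover the nuclear norm of a *completion* and the operator norm of a *sparse* matrix. They do not cover the two dual quantities treated here: the operator norm of a completion and the nuclear norm of a sparse matrix. Indeed, Johnson and Rodman [14] showed that contractive completions are governed by the prescribed submatrices only for very special patterns.

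### 1.3 Other approaches

General high-accuracy SDP solvers [13, 17] need at least quadratic time in the matrix order. So does the interior-point method for nuclear norms in [15]. First-order methods [8] typically compute a singular value decomposition per step, and their worst-case iteration counts are polynomial in $1/\epsilon$ or in a condition number. We know of no earlier subquadratic high-accuracy algorithm for (H), or for (SP) with $m=\Theta(n)$, even for tridiagonal data.

Several of our tools are borrowed. The one-column case of Lemma 4.1 is a form of Ameur's theorem on Hilbert couples [1]. The several-column case is close to the equivalence of the Choquet and dilation orders [3], and we prove it directly. The rational approximations follow Newman [16]. Treating logarithms by quadrature and repeated square roots follows [7].

## 2 Preliminaries

### 2.1 Notations and basic definitions

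We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_*$ for the nuclear norm, and $X[I,J]$ for a submatrix. The pattern $\operatorname{spar}(C)$ lists the nonzero positions of $C$. The pattern $\operatorname{clique}(A)$ contains all pairs of indices of nonzero rows of $A$. The map $\operatorname{proj}_F$ zeroes the entries outside a symmetric pattern $F$. Time is counted in real arithmetic operations. Tree decompositions have $O(n)$ bags, and we take their width to be $\tau\ge1$.

**Definition 2.1 (Admissible cost).** A continuous convex $f:[-1,1]\to\mathbb R$ is *admissible* if, for every small $\epsilon>0$, one can compute in $\log^{O(1)}(1/\epsilon)$ time a function

$$\tilde f(x)=c_0+c_1x-\sum_{l=1}^Lw_l\log(1-s_lx),\qquad w_l\ge0,\quad|s_l|<1,\tag{1}$$

with $|f-\tilde f|\le\epsilon$ on $[-1,1]$ and $|c_0|,|c_1|,w_l\le\exp(\log^{O(1)}(1/\epsilon))$.

Admissibility is preserved by sums, positive multiples and the reflection $x\mapsto-x$. Appendix B proves the following.

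**Lemma 2.2.** *Affine functions, $x^2$, and $(1+x)\log(1+x)$ are admissible.*

### 2.2 Elimination fronts and their quadratic lift

Given a numbering of the vertices of $\overline G$, define

$$I_j=\{1,\dots,j-1\},\qquad B_j=\{i>j: i\text{ is adjacent to some }k\le j\},\qquad J_j=\{j\}\cup B_j.$$

We call $J_j$ the $j$-th *front*. Let $F=\bigcup_jJ_j\times J_j$ and $\omega=\max_j|J_j|$.

Since $B_j\subseteq J_{j+1}$, the fronts containing a vertex $i$ form an interval that ends at $J_i$. Every clique $S$ of $\overline G$ lies in $J_{\min S}$. In particular $\overline E\subseteq F$.

**Proposition 2.3 (Small fronts; see [2]).** *From a tree decomposition of width $\tau$, a numbering with $\omega=O(\tau\log n)$ can be found in $n(\tau\log n)^{O(1)}$ time.*

*Proof.* Remove a centroid bag and recursively build path decompositions of the remaining subtrees. Concatenate them and add the centroid bag to every bag. This gives a path decomposition with bags of size $O(\tau\log n)$. Number the vertices in order of their last occurrence. Then $J_j$ lies in the last bag containing $j$. ∎

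The next lemma is the path case of the quadratic lift in [19, Section 4].

**Lemma 2.4 (Quadratic lift).** *The sets $J_j^{(2)}=\{(a,b):a,b\in J_j,\ a\ge b\}$ have size at most $\omega(\omega+1)/2$, and those containing a given pair form an interval.*

*Proof.* The intersection of two intervals is an interval. ∎

### 2.3 Matrix polynomials and matrix moments

Let $v(u)=(1,u,\dots,u^{k-1})^T\otimes I$.

**Proposition 2.5 (Dette and Studden [4]).**

*(a) A symmetric matrix polynomial of degree at most $2k-1$ is positive semidefinite on $[-1,1]$ if and only if it equals $(1+u)v^TG_+v+(1-u)v^TG_-v$ for some $G_\pm\succeq0$.*

*(b) Symmetric matrices $M_0,\dots,M_{2k-1}$ are the moments of a positive semidefinite matrix measure on $[-\rho,\rho]$ if and only if $[\rho M_{a+b}\pm M_{a+b+1}]_{a,b=0}^{k-1}\succeq0$. The measure can be chosen with finite support.*

We also need the crude bound

$$H_\pm:=\int_{-1}^1(1\pm u)\,v(u)v(u)^T\,du\ \succeq\ \big(2k\,(2k)!\big)^{-k}I.\tag{2}$$

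To see it in the scalar case, note that $(2k)!H_\pm$ is a positive definite integer matrix. Its determinant is at least $1$ and its norm is at most $2k\,(2k)!$. The block case follows by tensoring with $I$.

### 2.4 Solvers for small treewidth

**Proposition 2.6 (Gu and Song [11, Theorem 5.2]).** *Consider $\min\{\langle C,Z\rangle:\langle A_i,Z\rangle=b_i,\ Z\succeq0\}$ over matrices of order $N$, with linearly independent $A_i$. Suppose a tree decomposition of its extended aggregate sparsity graph is given, with bags of size at most $p$. Suppose every feasible $Z$ has $\|Z\|\le R$, and some feasible $Z$ has $Z\succeq rI$. Then a solution with objective error at most $\epsilon\|C\|_FR$ can be computed, in compact form, in $\tilde O(Np^{6.5}\log(R/(r\epsilon)))$ expected time.*

We use this result through the following format.

**Definition 2.7 (Local program).** An *$(N,p,\Gamma)$-local program* minimizes a linear function of at most $N$ scalars $z_i\in[-\Gamma,\Gamma]$, subject to at most $N$ constraints of the form

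$$P_a(z,u)\succeq0\quad\text{for all }u\in[-1,1].$$

Each $P_a$ is a symmetric matrix polynomial in $u$, of order and degree at most $p$, that is affine in $z$. We require:

1. (Width) A tree decomposition of the scalars is given, with $O(N)$ bags of size at most $p$, such that each constraint involves a single bag.
2. (Scale) All numerical coefficients have magnitude at most $\Gamma$.
3. (Interior) Some $z^\circ$ has $\|z^\circ\|_\infty\le\Gamma-1$ and $P_a(z^\circ,u)\succeq\Gamma^{-1}I$ for all $a$ and $u$.

Ordinary linear matrix inequalities are constraints of degree zero. Appendix A derives the following from Propositions 2.5 and 2.6.

**Proposition 2.8.** *A feasible, $\epsilon$-optimal point of an $(N,p,\Gamma)$-local program can be found in $N(p\log(N\Gamma/\epsilon))^{O(1)}$ expected time.*

## 3 Main results

We treat (SP) and its dual together. Let $A_0=I$. For $i=0,\dots,m$, fix numbers $b_i$ and $a_i\ge0$ and a bounded interval $\mathcal Y_i$. Put

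$$h_i(t)=\max_{y\in\mathcal Y_i}\big\{y(t-b_i)-\tfrac12a_iy^2\big\},\qquad f^*(\xi)=\max_{|x|\le1}\{\xi x-f(x)\}.$$

We solve the pair

$$\min_{\|X\|\le1}\ \Phi(X)=\langle C,X\rangle+\operatorname{tr}f(X)+\sum_{i=0}^mh_i(\langle A_i,X\rangle),\tag{P}$$

$$\min_{y_i\in\mathcal Y_i}\ \Psi(y)=\operatorname{tr}f^*\Big(-C-\sum_{i=0}^my_iA_i\Big)+\sum_{i=0}^m\big(b_iy_i+\tfrac12a_iy_i^2\big).\tag{D}$$

Define the Lagrangian

$$\mathcal L(X,y)=\langle C,X\rangle+\operatorname{tr}f(X)+\sum_i\big[y_i(\langle A_i,X\rangle-b_i)-\tfrac12a_iy_i^2\big].$$

Then $\Phi=\max_y\mathcal L$ and $-\Psi=\min_X\mathcal L$, so $\min\Phi=-\min\Psi$ by the minimax theorem. For $f=0$, the first term of (D) is the nuclear norm.

To recover (SP), take $a_i=0$ and $\mathcal Y_i=[0,1+2V/\epsilon]$, where $V$ bounds the absolute cost of (SP) over $\|X\|\le1$. If (SP) is feasible, then an $\epsilon$-optimal point of (P) exceeds its optimal cost by at most $\epsilon$ and violates each constraint by at most $\epsilon$.

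**The conversion.** We have $\|X\|<1$ if and only if $I-uX\succ0$ for all $u\in[-1,1]$. Imagine running Cholesky factorization on this whole pencil. Eliminating $I_j$ subtracts from the front $J_j$ the matrix $u^2T_j(u)$, where

$$T_j(u)=X[J_j,I_j]\,(I-uX[I_j,I_j])^{-1}X[I_j,J_j].$$

This is a *Stieltjes function*: it has the form $\int(1-ux)^{-1}\mu(dx)$ for a positive semidefinite matrix measure $\mu$. It depends on the entries outside $F$. We will show that an upper bound on $T_j$ by another Stieltjes function is all that needs to be remembered about those entries.

Fix $\delta\in(0,1/10]$ and set

$$\rho=1-\delta,\qquad\eta=\frac{\delta^3}{40n},\qquad\ell=\lceil\log_2(2/\delta)\rceil.$$

Let $r$ be the least even integer with $3^{-r}\le\eta$, and let $K=r(2\ell+1)$. Thus $K=O(\log(1/\delta)\log(n/\delta))$. With $\sigma_l=(2^l-1)/(2^l+1)$, define

$$q(x)=\prod_{l=-\ell}^{\ell}(1-\sigma_lx)^r,\qquad q^\#(x)=\prod_{l=-\ell}^{\ell}(x-\sigma_l)^r,$$

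$$\frac{q(u)q(x)-q^\#(u)q^\#(x)}{1-ux}=\sum_{a=0}^{K-1}\kappa_a(u)x^a.$$

The numerator vanishes when $ux=1$. Hence the quotient is a polynomial, and each $\kappa_a$ has degree less than $K$.

The unknowns are a symmetric matrix $Y$ with pattern $F$ and, for each $j$, symmetric matrices $M_{j,0},\dots,M_{j,K-1}$ indexed by $J_j$. They define

$$\widehat R_j(u)=\frac1{q(u)}\sum_{a=0}^{K-1}\kappa_a(u)M_{j,a}.$$

For a scalar $c$ and matrices $T,T'$ indexed by $J_j,J_{j+1}$, write $B=B_j$ and

$$\mathcal E_j(c,T,T')=\begin{bmatrix}c-uY[j,j]-u^2T[j,j]&Y[j,B]+uT[j,B]\\ Y[B,j]+uT[B,j]&T'[B,B]-T[B,B]\end{bmatrix}.$$

Since $B_n=\emptyset$, the matrix $\mathcal E_n$ is $1\times1$. The dependence on $T$ is through $-\Delta T\Delta$ with $\Delta=\operatorname{diag}(-u,I)$. So $\mathcal E_j$ decreases in $T$, and increases in $c$ and $T'$, in the semidefinite order. Put

$$L_j(u)=\mathcal E_j\Big(1-\delta,\ \frac{\widehat R_j(u)}{1-\eta},\ \frac{\widehat R_{j+1}(u)}{1+\eta}\Big),\qquad d_j(u)=L_j(u)[j,j].$$

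The converted constraints are, for $j=1,\dots,n$,

$$[\rho M_{j,a+b}\pm M_{j,a+b+1}]_{a,b=0}^{K/2-1}\succeq0,\qquad q(u)L_j(u)\succeq0\ \text{ for all }u\in[-1,1].\tag{CC}$$

Each $qL_j$ is a matrix polynomial of degree at most $K+1$ that is affine in the unknowns.

**Theorem 3.1 (Completion to a contraction).**

*(a) If $(Y,M)$ satisfies (CC), then there is $X\in\mathbb S^n$ with $\operatorname{proj}_FX=Y$, $\|X\|<1$, and*

$$\det(I-uX)\ge\prod_{j=1}^nd_j(u)\quad\text{for all }u\in[-1,1].$$

*(b) If $\|X\|\le1-3\delta$, then there is $M$ such that $(\operatorname{proj}_FX,M)$ satisfies (CC), $\delta\le d_j(u)\le2$, and*

$$\prod_{j=1}^nd_j(u)\ge\det((1-2\delta)I-uX)\quad\text{for all }u\in[-1,1].$$

*Moreover, $\|M_{j,a}\|\le\Gamma_0$ and every matrix in (CC) is $\succeq\Gamma_0^{-1}I$, where $\log\Gamma_0=\log^{O(1)}(n/\delta)$.*

Thus (CC) describes the partial matrices that have a contractive completion, up to a factor $1-3\delta$, using $K+1$ unknowns per pair in each front. It also controls $\log\det(I-uX)$ for every $u$ with a single completion. By (1), this is exactly what an admissible cost requires.

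> **Algorithm 1 (Spectral chordal conversion)**
>
> **Input.** Accuracy $\epsilon$, the data of (P), and a tree decomposition of $\overline G$.
>
> **Output.** A partial matrix $Y$ for (P) and a vector $y$ for (D).
>
> 1. (Ordering) Number the vertices by Proposition 2.3 and compute the fronts.
> 2. (Conversion) Replace $f$ by (1), replace $\|X\|\le1$ by (CC), and replace $\log\det(I-s_lX)$ by $\sum_j\log d_j(s_l)$.
> 3. (Numerical solution) Solve the resulting local program by Proposition 2.8, and output $Y$.
> 4. (Dual recovery) Repeat with slightly larger $a_i$ and higher accuracy, and output the maximizers $y_i$ in $h_i(\langle A_i,Y\rangle)$.

**Theorem 3.2 (Total complexity).** *Fix an admissible $f$. Let $U\ge2$ bound the magnitudes of all entries of the data and of the endpoints of the $\mathcal Y_i$. Let $0<\epsilon<1/2$ and $\Lambda=\log((m+n)U/\epsilon)$. Given a tree decomposition of $\overline G$ of width $\tau$, Algorithm 1 runs in*

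$$(m+n)(\tau\Lambda)^{O(1)}$$

*expected time. It outputs $y$ with $\Psi(y)\le\min\Psi+\epsilon$. It also outputs $Y=\operatorname{proj}_FX$ for some $X$ with $\|X\|\le1$ and $\Phi(X)\le\min\Phi+\epsilon$.*

*Proof.* Choose $\tilde f$ as in (1) with error $\epsilon/(8n)$, and let $\tilde\Phi$ be the corresponding objective. Then $|\Phi-\tilde\Phi|\le\epsilon/8$. We proceed in five steps.

**1. (The program.)** To (CC) we add three kinds of constraints, with an integer $\beta$ to be chosen below.

*Logarithms.* For each $j$ and $l$, put $g_0=d_j(s_l)$ and introduce private scalars $g_1,\dots,g_\beta,e_{jl}$ with

$$\begin{bmatrix}g_{i-1}&g_i\\g_i&1\end{bmatrix}\succeq0\quad(i=1,\dots,\beta),\qquad\begin{bmatrix}e_{jl}&1\\1&g_\beta\end{bmatrix}\succeq0.$$

These force $g_0>0$, and the least feasible $e_{jl}$ is $g_0^{-2^{-\beta}}$. Hence $2^\beta(e_{jl}-1)\ge-\log g_0$. At the least $e_{jl}$, the gap is at most $2^{-\beta}\log^2g_0$, provided $|\log g_0|\le2^\beta$.

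*Penalties.* For $i\ge1$, impose $t_i\ge h_i(\langle A_i,Y\rangle)$. This says that a quadratic polynomial in $y$ is nonnegative on $\mathcal Y_i$, so it has the form required by Definition 2.7.

*Trace.* With $z_0^\pm=0$, impose $z_j^+\ge z_{j-1}^++Y[j,j]$ and $z_j^-\le z_{j-1}^-+Y[j,j]$. Impose also $t_0\ge h_0(z_n^+)$ and $t_0\ge h_0(z_n^-)$. By convexity, $t_0\ge h_0(\operatorname{tr}Y)$, and equality can be attained.

The objective is

$$\langle C,Y\rangle+nc_0+c_1\operatorname{tr}Y+\sum_{j,l}w_l2^\beta(e_{jl}-1)+\sum_it_i.$$

**2. (Accuracy.)** At any feasible point, Theorem 3.1(a) gives a completion $X$ with $\tilde\Phi(X)$ at most the objective.

Conversely, let $X^\star$ solve (P), and apply Theorem 3.1(b) to $X=(1-3\delta)X^\star$. Since

$$(1-2\delta)I-s_lX\succeq(1-3\delta)(I-s_lX^\star),$$

we get $\prod_jd_j(s_l)\ge(1-3\delta)^n\det(I-s_lX^\star)$. So the program has a point whose objective is at most

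$$\tilde\Phi(X^\star)+\delta\cdot\operatorname{poly}(m,n,U,|c_1|)+n\Big(\sum_lw_l\Big)\Big(-\log(1-3\delta)+2^{-\beta}\log^2\delta\Big).$$

We can choose $\log(1/\delta)$ and $\beta$ of size $\Lambda^{O(1)}$ so that this is at most $\tilde\Phi(X^\star)+\epsilon/4$. Solving the program to accuracy $\epsilon/4$ then gives $\Phi(X)\le\min\Phi+\epsilon$.

**3. (Width.)** Let the $j$-th bag contain

- the entries of $Y$ indexed by $J_j^{(2)}$,
- all entries of $M_{j,a}$ and $M_{j+1,a}$, and
- the scalars $z_{j-1}^\pm$ and $z_j^\pm$.

By Lemma 2.4, these bags form a path decomposition. Each $A_i$ with $i\ge1$ is a clique of $\overline G$, so $\langle A_i,Y\rangle$ involves a single bag. For each $t_i$ and each logarithm chain, attach a pendant copy of the relevant bag that also holds its private scalars. All bags, orders and degrees are $O(K\omega^2+\beta)=(\tau\Lambda)^{O(1)}$.

**4. (Scale and interior.)** By Lemma 4.2 below, all coefficients are at most $\exp(\Lambda^{O(1)})$. So are the coordinates of the point in Step 2. For an interior point, apply Theorem 3.1(b) to $X=0$. Then take $g_i=\delta/2$ for $i\ge1$, $e_{jl}=4/\delta$, $z_j^\pm=\pm j$, and $t_i$ polynomially large.

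The program is therefore $(N,p,\Gamma)$-local with

$$N=(m+n)(\tau\Lambda)^{O(1)},\qquad p=(\tau\Lambda)^{O(1)},\qquad\log\Gamma=\Lambda^{O(1)}.$$

Proposition 2.8 gives the running time.

**5. (Dual recovery.)** Increase each $a_i$ by $\gamma=\epsilon/((m+1)U^2)$. This changes $\Psi$ by at most $\epsilon/2$. Solve the perturbed (P) to accuracy $\epsilon'$. Let $y$ maximize $\mathcal L(X,\cdot)$, which requires only $Y$, and let $y^\star$ solve the perturbed (D). By strong concavity,

$$\tfrac\gamma2\|y-y^\star\|^2\le\Phi(X)-\mathcal L(X,y^\star)\le\Phi(X)-\min\Phi\le\epsilon'.$$

The map $S\mapsto\operatorname{tr}f^*(S)$ is $1$-Lipschitz in the nuclear norm. So $\Psi$ is Lipschitz with constant $\operatorname{poly}(m,n,U)$, and some $\epsilon'$ with $\log(1/\epsilon')=O(\Lambda)$ suffices. ∎

The dense matrix $X$ cannot be written down in nearly-linear time, but $Y$ contains every entry that $C$ and the $A_i$ read. If $f$ is $c$-strongly convex, then $y$ also encodes the whole solution, through $X(y)=(f^*)'(-C-\sum_iy_iA_i)$. Indeed, $X(y)$ minimizes $\mathcal L(\cdot,y)$, so

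$$\tfrac c2\|X(y)-X^\star\|_F^2\le\mathcal L(X^\star,y)+\Psi(y)\le\epsilon.$$

**Theorem 3.3 (Hankel nuclear norm).** *Let $n_1,n_2\ge2$ and $U=2+\lambda+\|b\|$. An $\epsilon$-optimal point of (H) can be computed in $N\log^{O(1)}(NU/\epsilon)$ expected time.*

## 4 Completion by Stieltjes functions (Proof of Theorem 3.1)

We build the completion one front at a time. The difficulty is that a vertex entering the front needs entries against *all* eliminated vertices, and these entries must work for every $u$ at once. The following lemma supplies them.

**Lemma 4.1 (Column extension).** *Let $P(u)$ be affine in $u$ and positive definite on $[-1,1]$. Let $R(u)=\int(1-ux)^{-1}\mu(dx)$, where $\mu$ is a finitely supported positive semidefinite measure on $(-1,1)$, with rows and columns indexed by $J\supseteq B$. Suppose that*

$$W^TP(u)^{-1}W\preceq R(u)[B,B]\quad\text{for all }u\in[-1,1].$$

*Then $W$ can be extended by columns indexed by $J\setminus B$ to a matrix $\overline W$ with $\overline W^TP(u)^{-1}\overline W\preceq R(u)$ for all $u\in[-1,1]$.*

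The second lemma says that $K$ moments determine a Stieltjes function up to a small *relative* error.

**Lemma 4.2 (Finite description).** *On $[-1,1]$ we have $(\delta/3)^K\le q\le2^K$. Let $\mu$ be a positive semidefinite measure on $[-\rho,\rho]$, and put $M_a=\int x^aq(x)^{-1}\mu(dx)$ and $R(u)=\int(1-ux)^{-1}\mu(dx)$. Then*

$$(1-\eta)R(u)\preceq\frac1{q(u)}\sum_a\kappa_a(u)M_a\preceq(1+\eta)R(u)\quad\text{for all }u\in[-1,1].$$

We also use one step of Gaussian elimination. Fix $u$ and $c$, and let $X$ agree with $Y$ on $J_j\times J_j$. Write

$$P_j=cI-uX[I_j,I_j],\qquad T_j=X[J_j,I_j]P_j^{-1}X[I_j,J_j],$$

and suppose that $P_j\succ0$. Let $d$ be the top-left entry of $\mathcal E_j(c,T_j,T')$, and let $g$ be the rest of its first column. Block inversion gives $\det P_{j+1}=d\det P_j$. If $d>0$, then $P_{j+1}\succ0$ and

$$X[B_j,I_{j+1}]\,P_{j+1}^{-1}\,X[I_{j+1},B_j]=T_j[B_j,B_j]+gg^T/d.\tag{3}$$

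Hence, when $d>0$, we have $\mathcal E_j(c,T_j,T')\succeq0$ exactly when $T'[B_j,B_j]$ dominates (3).

*Proof of Theorem 3.1(a).* By Proposition 2.5(b), there are finitely supported measures $\mu_j$ on $[-\rho,\rho]$ with $M_{j,a}=\int x^aq^{-1}d\mu_j$. Let $R_j$ be their Stieltjes functions, and take $c=1$.

We construct $X$ on the indices $I_j\cup J_j$ by induction on $j$. It will agree with $Y$ on $F$, and for all $u\in[-1,1]$ it will satisfy

$$P_j\succ0,\qquad T_j\preceq R_j,\qquad\det P_j\ge\prod_{k<j}d_k.\tag{4}$$

For $j=1$, take $X=Y[J_1,J_1]$, so that $T_1=0$.

Suppose that (4) holds for $j$. Lemma 4.2 gives $T_j\preceq\widehat R_j/(1-\eta)$ and $R_{j+1}\succeq\widehat R_{j+1}/(1+\eta)$. By the monotonicity of $\mathcal E_j$,

$$\mathcal E_j(1,T_j,R_{j+1})\succeq L_j+\operatorname{diag}(\delta,0)\succeq0.$$

In particular $d\ge d_j+\delta>0$. So $P_{j+1}\succ0$, and the determinant bound in (4) passes to $j+1$. If $j=n$, we are done, because $P_{n+1}(\pm1)\succ0$ means $\|X\|<1$.

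Otherwise, (3) shows that $W=X[I_{j+1},B_j]$ satisfies $W^TP_{j+1}^{-1}W\preceq R_{j+1}[B_j,B_j]$ for all $u$. Apply Lemma 4.1 with $J=J_{j+1}$, and set

$$X[I_{j+1},J_{j+1}]=\overline W,\qquad X[J_{j+1},J_{j+1}]=Y[J_{j+1},J_{j+1}].$$

Then $T_{j+1}\preceq R_{j+1}$.

It remains to check that the new columns of $\overline W$ overwrite no entry of $Y$. Let $i\in J_{j+1}\setminus B_j$ and $k\le j$. If $(k,i)\in F$, then $i\in J_l$ for some $l\le k$. The fronts containing $i$ form an interval ending at $J_i$, and $l\le j<i$. So $i\in B_j$, a contradiction. ∎

*Proof of Theorem 3.1(b).* Take $c=1-2\delta$ and $Y=\operatorname{proj}_FX$. Then $cI-uX\succeq\delta I$. Its pivots $d_j^\circ$ are at least $\delta$, and their product is $\det(cI-uX)$. Also $\|T_j\|\le1/\delta$.

Each $T_j$ is the Stieltjes function of a measure $\mu_j^\circ$ supported on the eigenvalues of $X[I_j,I_j]/c$. These lie in $[-\rho,\rho]$. By (3), the matrix $\mathcal E_j^\circ=\mathcal E_j(c,T_j,T_{j+1})$ is positive semidefinite, with top-left entry $d_j^\circ$.

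To gain a margin, let $\nu$ be the uniform probability measure on $[-\rho,\rho]$. Its Stieltjes function $\psi$ satisfies $1\le\psi\le1/\delta$. Put

$$\theta=\frac{\delta^2}{2n},\qquad\mu_j=\mu_j^\circ+j\theta\,\nu I,\qquad M_{j,a}=\int x^aq^{-1}d\mu_j.$$

Then $R_j=T_j+j\theta\psi I$. Here $j\theta\psi\le\delta/2$, so $\|R_j\|\le2/\delta$ and

$$\mathcal E_j(1-\delta,R_j,R_{j+1})=\mathcal E_j^\circ+\operatorname{diag}(\delta-u^2j\theta\psi,\ \theta\psi I)\succeq\mathcal E_j^\circ+\theta I.$$

By Lemma 4.2,

$$\frac{\widehat R_j}{1-\eta}\preceq(1+3\eta)R_j,\qquad\frac{\widehat R_{j+1}}{1+\eta}\succeq(1-2\eta)R_{j+1}.$$

Passing to $L_j$ therefore loses at most $(10\eta/\delta)I=(\theta/2)I$, and

$$L_j\succeq\mathcal E_j^\circ+(\theta/2)I.$$

This proves $d_j\ge d_j^\circ\ge\delta$ and the determinant bound. It also gives $qL_j\succeq(\delta/3)^K(\theta/2)I$. Since $\widehat R_j\succeq0$, we have $d_j\le2$.

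The moment matrices in (CC) dominate $\theta2^{-K}\int(\rho\pm x)vv^Td\nu$, with $k=K/2$. Substituting $x=\rho u$ and using (2) bounds this below by $\theta2^{-K^{O(1)}}I$. Finally, $\|M_{j,a}\|\le(3/\delta)^K\|R_j(0)\|\le2(3/\delta)^K/\delta$. ∎

### 4.1 Extending by new columns (Proof of Lemma 4.1)

Factoring the atoms of $\mu$ gives $R(u)=\Omega^TQ(u)^{-1}\Omega$, where $Q(u)$ is diagonal with entries of the form $1-ux$. Let $\Omega_B$ denote the columns of $\Omega$ indexed by $B$. We claim that some $V$ satisfies

$$V^T\Omega_B=W,\qquad V^TQ(\pm1)V\preceq P(\pm1).\tag{5}$$

The claim proves the lemma. Both pencils are affine, so $V^TQ(u)V\preceq P(u)$ on all of $[-1,1]$. This says $\|Q^{1/2}VP^{-1/2}\|\le1$, and hence $VP^{-1}V^T\preceq Q^{-1}$. So $\overline W=V^T\Omega$ is the required extension.

Suppose the claim is false. The matrices $V$ satisfying the two inequalities in (5) form a compact convex set. By separation, there is $H$ such that the maximum of $2\langle H,V^T\Omega_B\rangle$ over this set is less than $2\langle H,W\rangle$.

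The point $V=0$ is strictly feasible. Lagrange duality therefore gives $Z_\pm\succeq0$ such that, for *every* $V$,

$$2\langle H,V^T\Omega_B\rangle+\sum_\pm\big\langle Z_\pm,\ P(\pm1)-V^TQ(\pm1)V\big\rangle<2\langle H,W\rangle,\tag{6}$$

with a gap that is uniform in $V$. Adding $tI$ to both $Z_\pm$ raises the left side by at most $t\operatorname{tr}(P(1)+P(-1))$. So we may assume that $Z_\pm\succ0$.

Two positive definite matrices are simultaneously diagonalizable by congruence. Hence there are a basis $z_k$ and numbers $|u_k|<1$ with

$$Z_\pm=\sum_k\frac{1\pm u_k}2\,z_kz_k^T.$$

Expand $H=\sum_kz_k\lambda_k^T$. The left side of (6) becomes

$$\sum_k\Big[2(Vz_k)^T\Omega_B\lambda_k-(Vz_k)^TQ(u_k)(Vz_k)+z_k^TP(u_k)z_k\Big].$$

Because the $z_k$ form a basis, we may choose $V$ with $Vz_k=Q(u_k)^{-1}\Omega_B\lambda_k$ for all $k$. The sum is then

$$\begin{aligned}\sum_k\Big[\lambda_k^TR(u_k)[B,B]\lambda_k+z_k^TP(u_k)z_k\Big]&\ge\sum_k\Big[\lambda_k^TW^TP(u_k)^{-1}W\lambda_k+z_k^TP(u_k)z_k\Big]\\&\ge2\sum_kz_k^TW\lambda_k=2\langle H,W\rangle.\end{aligned}$$

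This contradicts (6). ∎

### 4.2 Describing a Stieltjes function by moments (Proof of Lemma 4.2)

We have $1-|\sigma_l|\ge2/(2^\ell+1)\ge\delta/3$, which gives the bounds on $q$.

Let $\varphi=q^\#/q$. With $t=(1+x)/(1-x)$,

$$\frac{x-\sigma_l}{1-\sigma_lx}=\frac{t-2^l}{t+2^l}.$$

Every such factor has modulus at most $1$ on $[-1,1]$. If $|x|\le\rho$, then $2^{-\ell}\le t\le2^\ell$. So some $l$ has $1\le t/2^l\le2$, and its factor is at most $1/3$.

Thus $|\varphi(u)|\le1$ on $[-1,1]$, and $|\varphi(x)|\le3^{-r}\le\eta$ on $[-\rho,\rho]$. The lemma follows from the identity

$$\frac1{q(u)}\sum_a\kappa_a(u)M_a=\int\frac{1-\varphi(u)\varphi(x)}{1-ux}\,\mu(dx).\qquad∎$$

## 5 Hankel nuclear norm minimization (Proof of Theorem 3.3)

We construct a sparse matrix whose nuclear norm tracks that of $\mathcal H(x)$, up to a scale factor and an additive constant. As is usual for Hankel matrices, we begin in the Fourier basis.

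Let $\mathcal F=N^{-1/2}[e^{2\pi\mathrm ikl/N}]_{k,l=0}^{N-1}$, and write $x=\mathcal Fy$ and $D=\operatorname{diag}(y)$. The $(i,j)$ entry of $\sqrt N\,\mathcal FD\mathcal F$ is $x_{(i+j)\bmod N}$. Let $E_i$ be the diagonal projector onto the first $n_i$ coordinates. Then

$$\|\mathcal H(x)\|_*=\sqrt N\,\|\Pi_1D\Pi_2\|_*,\qquad\Pi_1=\mathcal F^*E_1\mathcal F,\quad\Pi_2=\mathcal FE_2\mathcal F^*.$$

Comparison with $x=0$ shows that the minimizer of (H) has norm at most $2\|b\|$. We may therefore confine the real and imaginary parts of each $y_l$ to $[-2U,2U]$.

**The projectors are functions of sparse matrices.** For $a=0,\dots,N-1$, define

$$t^{(i)}_a=\frac12\Big[\cos\frac{\pi(2a-n_i+1)}N-\cos\frac{\pi n_i}N\Big].$$

Consecutive values of $\cos(\pi k/N)$, for $0\le k\le N$, differ by at least $2\sin^2(\pi/2N)\ge2/N^2$. Hence $t_a^{(i)}\in[N^{-2},1]$ for $a<n_i$, and $t_a^{(i)}\in[-1,-N^{-2}]$ otherwise.

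Each $t^{(i)}$ is a linear combination of $1$ and $e^{\pm2\pi\mathrm ia/N}$. So the Hermitian matrices

$$S_1=\mathcal F^*\operatorname{diag}(t^{(1)})\mathcal F,\qquad S_2=\mathcal F\operatorname{diag}(t^{(2)})\mathcal F^*$$

are cyclically tridiagonal, and $\Pi_i$ projects onto the positive eigenspace of $S_i$.

For an integer $r$ to be chosen, let

$$p(t)=\prod_{l=0}^{\lceil2\log_2N\rceil}(t+2^{-l})^r.$$

As in Section 4.2, $|p(-t)|\le3^{-r}p(t)$ for $t\in[N^{-2},1]$. Put

$$\Sigma_i=\big(p(S_i)^2+p(-S_i)^2\big)^{1/2}\succeq p(0)I,\qquad\widetilde\Pi_i=p(S_i)\Sigma_i^{-1}.$$

Then $\|\widetilde\Pi_i-\Pi_i\|\le3^{-r}$, and so

$$\big\|\widetilde\Pi_1D\widetilde\Pi_2-\Pi_1D\Pi_2\big\|_*\le2\cdot3^{-r}\|y\|_1.\tag{7}$$

**A sparse matrix with the same nuclear norm.** For $\beta>0$, define

$$\mathcal M(y)=\begin{bmatrix}D&0&\beta p(-S_1)\\0&0&-\beta p(S_1)\\\beta p(-S_2)&-\beta p(S_2)&0\end{bmatrix}.$$

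**Lemma 5.1.** *We have*

$$0\le\|\mathcal M(y)\|_*-\|\widetilde\Pi_1D\widetilde\Pi_2\|_*-\beta\operatorname{tr}(\Sigma_1+\Sigma_2)\le\frac{\|y\|^2}{2\beta p(0)}.$$

*Proof.* The matrices

$$Q_i=\begin{bmatrix}p(S_i)&p(-S_i)\\p(-S_i)&-p(S_i)\end{bmatrix}(I_2\otimes\Sigma_i^{-1})$$

are unitary. Multiplying $\mathcal M$ by $Q_1^*\oplus I$ on the left and by $Q_2\oplus I$ on the right gives

$$\mathcal M'=\begin{bmatrix}D_{11}&D_{12}&0\\D_{21}&D_{22}&\beta\Sigma_1\\0&\beta\Sigma_2&0\end{bmatrix},\qquad D_{11}=\widetilde\Pi_1D\widetilde\Pi_2,\qquad\sum_{i,j}\|D_{ij}\|_F^2=\|y\|^2.$$

Recall that $\|\mathcal M'\|_*$ is the maximum of $\operatorname{Re}\langle Z,\mathcal M'\rangle$ over contractions $Z$. For the lower bound, let $Z_{11}$ be the unitary polar factor of $D_{11}$, let $Z_{23}=Z_{32}=I$, and set the other blocks to zero.

For the upper bound, let $Z$ be any contraction. Put

$$e_1=N-\operatorname{Re}\operatorname{tr}Z_{23},\qquad e_2=N-\operatorname{Re}\operatorname{tr}Z_{32}.$$

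The second block row of $Z$ is a contraction, and $\|I-Z_{23}\|_F^2\ge0$. Hence

$$\|Z_{21}\|_F^2+\|Z_{22}\|_F^2\le N-\|Z_{23}\|_F^2\le2e_1.$$

The second block column likewise gives $\|Z_{12}\|_F^2\le2e_2$. So

$$s^2:=\|Z_{12}\|_F^2+\|Z_{21}\|_F^2+\|Z_{22}\|_F^2\le2(e_1+e_2).$$

The Hermitian part of $I-Z_{23}$ is positive semidefinite. Therefore $\operatorname{Re}\langle Z_{23},\Sigma_1\rangle\le\operatorname{tr}\Sigma_1-p(0)e_1$, and similarly for $Z_{32}$. Altogether,

$$\operatorname{Re}\langle Z,\mathcal M'\rangle\le\|D_{11}\|_*+\beta\operatorname{tr}(\Sigma_1+\Sigma_2)+\|y\|s-\tfrac12\beta p(0)s^2.$$

Maximizing over $s$ finishes the proof. ∎

*Proof of Theorem 3.3.* By (7) and Lemma 5.1, we can choose $r$ and $\log\beta$ of size $\log^{O(1)}(NU/\epsilon)$ so that

$$\tfrac12\|y-\mathcal F^*b\|^2+\lambda\sqrt N\,\|\mathcal M(y)\|_*\tag{8}$$

equals the objective of (H) plus a constant, to within $\epsilon/4$ on the box.

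Form the real matrix $\mathcal R=\begin{bmatrix}\operatorname{Re}\mathcal M&-\operatorname{Im}\mathcal M\\\operatorname{Im}\mathcal M&\operatorname{Re}\mathcal M\end{bmatrix}$. Then $\begin{bmatrix}0&\mathcal R\\\mathcal R^T&0\end{bmatrix}$ is symmetric of order $12N$, and its nuclear norm is $4\|\mathcal M\|_*$. So (8) is an instance of (D) with $f=0$, in the $2N$ real variables $\operatorname{Re}y_l$ and $\operatorname{Im}y_l$. The multiplier of the identity is fixed at zero.

Group the twelve indices that belong to each position $l\in\mathbb Z_N$. The coefficient matrix of each variable is supported within one group. The constant term couples only groups at cyclic distance at most $\deg p$. Windows of $\deg p+1$ consecutive groups, each joined with the first $\deg p$ groups, form a path decomposition of width $O(\deg p)$.

Both this width and the logarithms of all entries are $\log^{O(1)}(NU/\epsilon)$. Apply Theorem 3.2 with accuracy $\epsilon/2$, and recover $x=\mathcal Fy$ by a fast Fourier transform. ∎

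## 6 Conclusions and future directions

Small treewidth in the extended graph $\overline G$ gives nearly-linear time well beyond the semidefinite cone. It suffices for two-sided eigenvalue bounds, nuclear norms, eigenvalue sums, Frobenius norms and quantum entropies. The one addition to chordal conversion is that each front remembers its Cholesky update for the whole pencil $I-uX$, as a function of $u$. The quadratic lift then keeps the converted problem sparse.

The result has several limits.

- It is a bound on arithmetic operations, with large and unoptimized exponents on $\tau$ and on the logarithms. We have run no numerical experiments.
- Theorem 3.3 does not cover missing samples, because constraints on individual entries of $x$ are not local in the Fourier basis.
- Lemma 4.1 depends on the simultaneous diagonalization of *two* matrices. We do not know how to handle three or more dense blocks tied by a constraint such as $X_1+X_2+X_3=I$, or the quantum relative entropy with both arguments variable.

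## Appendix A Local programs in standard form (Proof of Proposition 2.8)

Let $\xi=\min\{1/(2\Gamma),\ \epsilon/(4N\Gamma^3)\}$. Replace each $P_a$ by $P_a-\xi I$, and shrink the box to $|z_i|\le\Gamma-\xi$. Moving an optimal point toward $z^\circ$ by the fraction $\xi\Gamma$ makes it feasible for the tightened program. So the optimum rises by at most $2\xi N\Gamma^3\le\epsilon/2$.

Introduce scalars $Z_i^\pm\ge0$ and, for each constraint, Gram matrices $G_a^\pm\succeq0$ as in Proposition 2.5(a) with $k=p$. Place all of them as diagonal blocks of one matrix $Z\succeq0$. With $z_i=Z_i^+-\Gamma+\xi$, impose

$$Z_i^++Z_i^-=2(\Gamma-\xi),\qquad(1+u)v^TG_a^+v+(1-u)v^TG_a^-v=P_a(z,u)-\xi I.$$

The second identity gives one equation for each power of $u$ and each lower-triangular entry. We verify the hypotheses of Proposition 2.6.

1. (Independence) Each $Z_i^-$ occurs in only one equation. Each pair $G_a^\pm$ occurs only in the equations of constraint $a$. The pair maps onto all symmetric matrix polynomials of degree less than $2p$, because the cone in Proposition 2.5(a) has nonempty interior.

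2. (Width) In each given bag, replace $z_i$ by the two indices of $Z_i^\pm$. For each constraint, attach a pendant copy of its bag that also holds the indices of $G_a^\pm$. Every equation is supported in one bag, and the objective is diagonal. The bags have size $O(p^2)$.

3. (Outer radius) Take the trace of the second identity and integrate over $[-1,1]$. By (2), $\operatorname{tr}G_a^\pm\le\Gamma^22^{p^{O(1)}}$. Hence $\|Z\|\le\operatorname{tr}Z\le N\Gamma^22^{p^{O(1)}}$.

4. (Inner radius) Let $r_0=1/(4p\Gamma)$. Since $v^Tv\preceq pI$, the polynomial $P_a(z^\circ,u)-\xi I-2r_0v^Tv$ is positive semidefinite on $[-1,1]$. Adding $r_0I$ to both of its Gram matrices gives a feasible block-diagonal $Z\succeq r_0I$.

Proposition 2.6 now reaches objective error $\epsilon/2$ in the stated time. Because of the tightening, the resulting $z$ is feasible for the original program even if each equation holds only up to a residual of $\xi/(2p^2)$. ∎

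## Appendix B Admissible costs (Proof of Lemma 2.2)

Affine functions need no approximation. For $0<s\le1/2$ and $|x|\le1$,

$$\big|x^2+s^{-2}\log(1-sx)+s^{-2}\log(1+sx)\big|\le s^2,$$

which handles $x^2$.

For the entropy, put $\xi=1+x\in[0,2]$, $\alpha=2^{-k}$ and $\beta=2^k$. Then

$$(\xi+\alpha)\log(\xi+\alpha)=(\xi+\beta)\log(\xi+\beta)-(\beta-\alpha)-\int_\alpha^\beta\log(\xi+t)\,dt.$$

The left side is within $O(k2^{-k})$ of $\xi\log\xi$. The first term on the right is within $2/\beta$ of its tangent at $\xi=0$.

On each dyadic interval $[2^i,2^{i+1}]$, the function $t\mapsto\log(\xi+t)$ is within $9^{-k}$ of its Taylor polynomial of degree $2k-1$ at the midpoint. The $k$-point Gauss–Legendre rule has positive weights and is exact in that degree. Applying it on all $2k$ intervals approximates the integral to within $2^{k+1}9^{-k}$.

Each node $t$ contributes a positive multiple of

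$$-\log(\xi+t)=-\log(1+t)-\log\Big(1+\frac x{1+t}\Big),$$

which has the form (1). Taking $k=O(\log(1/\epsilon))$ completes the proof. ∎
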